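\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\area}{\operatorname{area}}
\newcommand{\nR}{\mathsf R}
\newcommand{\nF}{\mathsf F}
\newcommand{\nE}{\mathsf E}
\newcommand{\nV}{\mathsf V}
\newcommand{\nG}{\mathsf G}

\begin{document}

\begin{center}
{\bf\LARGE Total curvature and topology of\\[1mm] least area bubble clusters in $\R^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ \ Let $\Sigma\subset\R^3$ have least area among the surfaces which enclose and separate $k$ given volumes, and let $\varrho$ be the ratio of the largest volume to the smallest. We prove that the numbers of regions, faces, edges and vertices of $\Sigma$, the sum of the genera of its regions and its total curvature are all at most $Ck\log(2\min\{k,\varrho\})$, with $C$ an absolute constant. The order of growth is optimal for comparable volumes, and optimal up to the logarithm for arbitrary volumes.

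It follows that, for each $k$, only finitely many topological types occur as the volumes vary. It also follows that, in a least area cluster of equal bubbles, the average numbers of connected components and of faces per bubble are bounded independently of the number of bubbles.

\medskip
\noindent{\bf Keywords}\ \ Soap bubble clusters, foams, stability, total curvature, isoperimetric problem.

\medskip
\noindent{\bf Mathematics Subject Classification (2020)}\ \ 53A10, 49Q20, 49Q05
}
\end{quote}

\section{Introduction}

A cluster of soap bubbles tends to minimize area among the surfaces which enclose and separate $k$ prescribed volumes. Almgren \cite{almgren} proved that a minimizer exists, and Taylor \cite{taylor} that in $\R^3$ it obeys Plateau's laws: it is made of faces of constant mean curvature, which meet in threes along edges, and the edges meet in fours at vertices. These theorems describe a minimizer locally. They allow a bubble to have any number of connected components, each with any genus and any number of faces. Heppes conjectured that the bubbles are always connected \cite[Problem 5]{SM}. Short of this, one would like to know whether the topology of a minimizer is controlled by $k$ alone, and how fast it can grow with $k$.

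For few bubbles there is a complete answer. Hutchings \cite{hutchings} bounded the number of components of a minimizing double bubble, and this was a main step in the proof of the double bubble conjecture by Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR}. Milman and Neeman \cite{MN} showed that, for $k\le n$, the bubbles of a minimizer in $\R^n$ are connected and have spherical faces. Recent preprints \cite{wang,S1,S2,S3} establish Sullivan's conjecture that the standard cluster is the minimizer for $k\le n+1$. In $\R^3$ this covers $k\le4$.

Much less is known for $k\geq 5$. Leonardi and Maggi \cite{LM} proved by compactness that only finitely many types occur for volumes close to a given vector. Their argument gives no estimate and does not apply when the ratios of the volumes degenerate. Kusner \cite{kusner} showed that the cells of a periodic foam with equal pressures have on average more than $13.39$ faces. We know of no general upper bound on the number of components or of faces of a minimizer with $k\geq5$ bubbles, even for equal volumes.

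In this paper we obtain such bounds, for every $k$ and all volumes. We prove (Theorem \ref{main}) that the numbers of components, faces, edges and vertices, the total genus and the total curvature are at most $Ck\log 2k$, and that they are bounded linearly in $k$ when the volumes are comparable. So there are finitely many topological types for each $k$ (Corollary \ref{finite}). For equal volumes, the average bubble has a bounded number of components and of faces (Corollary \ref{average}). This is an averaged form of Heppes' conjecture; we do not prove the conjecture itself. The optimality of the estimate is discussed in Section \ref{optimal}.

We pass from stability to topology through the total curvature, as in Souam's work \cite{souam} on stable constant mean curvature surfaces in conformally flat manifolds. He tests stability with the coordinates of a conformal map of the ambient space into $\mathbb S^3$. This bounds the total curvature by the area of the spherical image, and the Gauss equation and the Gauss--Bonnet formula turn that bound into a topological one. Our argument for clusters differs in three ways. The terms of the second variation carried by the edges are removed by summing over the bubbles, a device of Milman and Neeman \cite{MN}. As there are $k$ volume constraints, Hersch's balancing lemma is replaced by a decomposition theorem of Grigor'yan, Netrusov and Yau \cite{GNY}, used with conformal maps in the manner of Kokarev \cite{kokarev}. Finally, the spherical areas are estimated by comparison instead of through the Willmore functional. The main new point is that the cost of restoring the volumes in these comparisons is summable over all length scales, however different the volumes are. The idea of deleting a component and restoring the volumes is due to Hutchings \cite{hutchings}. For smooth minimal surfaces, bounds on the genus in terms of the index were recently obtained by Caniato \cite{caniato}.

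\section{Preliminaries}\label{prelim}

The letter $C$ stands for absolute positive constants, whose value may change from line to line. We write $|E|$ for the volume of $E\subset\R^3$.

A $k$-cluster is a family of disjoint sets $\Omega_1,\dots,\Omega_k\subset\R^3$ of finite volume and finite perimeter. We call $\Omega_0$ the complement of their union, and we call $\Omega_0,\dots,\Omega_k$ the {\it cells}. The area of the cluster is half the sum of the perimeters of the cells. For $v\in[0,\infty)^k$, let $I(v)$ be the infimum of the areas of the clusters with $|\Omega_i|=v_i$. The infimum is attained, and a minimizer can be represented by open cells with $\Omega_1,\dots,\Omega_k$ bounded \cite{almgren}, \cite[Part IV]{maggi}. Unless otherwise stated, all the $v_i$ are positive.

Let $\Sigma=\bigcup_i\partial\Omega_i$ be the boundary of a minimizer. It is compact and connected (see \cite{MN}). By \cite{taylor}, near each of its points $\Sigma$ is the image of one of three cones under a $\mathcal C^{1,\alpha}$ diffeomorphism whose differential at the vertex is an isometry. These are a plane, three half-planes meeting at $120^\circ$, and the cone over the edges of a regular tetrahedron. The local chambers lie in different cells. The connected components of the sets of points of these three kinds are the {\it faces}, {\it edges} and {\it vertices}. An edge may be a closed curve. Away from the vertices, the faces are smooth up to the edges \cite{KNS}.

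The connected components of $\R^3\setminus\Sigma$, the unbounded one included, will be called {\it regions}. The boundary of a region is a closed surface, and it is connected because $\Sigma$ is. We denote by $\nR,\nF,\nE,\nV$ the numbers of regions, faces, edges and vertices, and by $\nG$ the sum of the genera of the boundaries of the regions. All these numbers are finite.

Call $\Sigma_{ij}$ the union of the faces between $\Omega_i$ and $\Omega_j$, and $\sigma$ the second fundamental form. There are {\it pressures} $p_0=0,p_1,\dots,p_k$ such that the mean curvature of $\Sigma_{ij}$ is $H=p_i-p_j$, and
\begin{equation}\label{first}
\int_\Sigma \operatorname{div}_\Sigma X\,dA=2\sum_i p_i\int_{\Omega_i}\operatorname{div}X
\end{equation}
for every smooth vector field $X$. The volumes can be varied independently by smooth deformations. Hence, if $e_i$ is the $i$-th coordinate vector,
\begin{equation}\label{slope}
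I(v+te_i)\le I(v)+2p_it+o(t)\quad\text{as } t\to0 .
\end{equation}

A {\it test function} is a family of smooth functions $f_{ij}=-f_{ji}$ on the $\Sigma_{ij}$ which vanish near the vertices and satisfy $f_{ij}+f_{jl}+f_{li}=0$ along the edges. The second variation is the quadratic form
$$
Q(f)=\sum_{i<j}\left(\int_{\Sigma_{ij}}\big(|\nabla f_{ij}|^2-|\sigma|^2f_{ij}^2\big)\,dA-\int_{\partial\Sigma_{ij}}q_{ij}f_{ij}^2\,ds\right).
$$
The functions $q_{ij}=q_{ji}$ are linear in $\sigma$, and we only need to know that $q_{ij}+q_{jl}+q_{li}=0$ along each edge. A minimizer is stable: $Q(f)\geq0$ whenever $\sum_j\int_{\Sigma_{ij}}f_{ij}\,dA=0$ for $i=1,\dots,k$. We refer to \cite[Section 3]{HMRR} and \cite{MN} for these facts. Stability will be used in the following form.

\begin{lemma}\label{disjoint}
Let $g_0,\dots,g_k$ be smooth functions on $\R^3$ with disjoint supports. Then at least one of them satisfies
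$$\int_\Sigma|\sigma|^2g^2\,dA\le\int_\Sigma|\nabla g|^2\,dA .$$
\end{lemma}

\begin{proof}
Suppose that the inequality fails for all of them. After multiplication by logarithmic cut-off functions, we may assume that they vanish near the vertices.

Let $g$ be one of these functions. For $0\le l\le k$, define a test function by $f^l_{ij}=(\delta_{il}-\delta_{jl})g$. We have $\sum_l(\delta_{il}-\delta_{jl})^2=2$ for all $i\neq j$, so the edge terms cancel in the sum, and
$$\sum_{l=0}^kQ(f^l)=2\int_\Sigma\big(|\nabla g|^2-|\sigma|^2g^2\big)\,dA<0 .$$
Thus $Q(f^l)<0$ for some $l$. We obtain in this way $k+1$ test functions with disjoint supports on which $Q$ is negative. A nontrivial linear combination of them satisfies the $k$ volume constraints, and this contradicts stability.
\end{proof}

By an annulus we mean a set $A=\{x\in\R^3:\ r\le|x-a|<R\}$ with $0\le r<R<\infty$, and we put $2A=\{x:\ r/2\le|x-a|<2R\}$. The next result takes the place of Hersch's lemma.

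\begin{lemma}\label{gny}\cite[Theorem 1.1]{GNY}
Let $\mu$ be a finite Borel measure on $\R^3$ without atoms, and let $J\geq1$ be an integer. There are annuli $A_1,\dots,A_J$ such that the sets $2A_\alpha$ are disjoint and $\mu(A_\alpha)\geq\mu(\R^3)/(CJ)$ for all $\alpha$.
\end{lemma}

We now relate curvature and topology. The computation leading to (\ref{GB}) is essentially that of Kusner \cite{kusner}.

\begin{proposition}\label{count}
If $\int_\Sigma|\sigma|^2dA$ is finite, then
$$\nF+\nE+\nV+\nG\le C\Big(\nR+\int_\Sigma|\sigma|^2\,dA\Big).$$
\end{proposition}

\begin{proof}
Let $L$ be the number of closed edges. Four ends of edges arrive at each vertex, so $\nE=2\nV+L$. A face lies on the boundary of two regions, an edge of three and a vertex of four. Adding the Euler characteristics of the boundaries of the regions gives $2\nR-2\nG=2\sum_F\chi(F)-6\nV+4\nV$, where $F$ runs over the faces. That is,
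\begin{equation}\label{euler}
\sum_F\chi(F)=\nV+\nR-\nG .
\end{equation}

Six corners of faces meet at each vertex, each with angle $\theta=\arccos(-1/3)$. Remove the balls of radius $\varepsilon$ around the vertices and apply the Gauss--Bonnet formula to the truncated faces. Along an edge the three conormals add up to zero, and so do the three geodesic curvatures.

Consider one of the new boundary arcs, and take the corresponding vertex as origin. Its geodesic curvature is $-(1+O(\varepsilon|\sigma|))/|x^\top|$, where the tangential part $x^\top$ of the position vector has length $\varepsilon(1+o(1))$. Since $|\sigma|$ is square integrable, we can let $\varepsilon\to0$ along a sequence for which the integrals of $|\sigma|$ over the arcs tend to zero. The total geodesic curvature of each arc then tends to $-\theta$, and the angles at its two ends tend to $\pi/2$. Calling $K$ the Gauss curvature and using (\ref{euler}), we get
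\begin{equation}\label{GB}
\int_\Sigma K\,dA=2\pi\sum_F\chi(F)-6(\pi-\theta)\nV=2\pi(\nR-\nG)-(4\pi-6\theta)\nV .
\end{equation}
Here $4\pi-6\theta>1$. By the Gauss equation, $|\sigma|^2=4H^2-2K\geq-2K$. Hence
$$\nV+2\pi\nG\le2\pi\nR+\frac12\int_\Sigma|\sigma|^2\,dA .$$

It remains to bound $\nF$ and $L$. A real linear combination of the oriented faces is a $2$-cycle as soon as it satisfies one linear equation for each edge. By Alexander duality, $H_2(\Sigma;\R)$ has dimension $\nR-1$. Therefore
$$\nF\le\nE+\nR=2\nV+L+\nR .$$
Each closed edge accounts for three boundary circles of faces, so $\sum_F\chi(F)\le2\nF-3L$. With (\ref{euler}), these two inequalities give $L\le3\nV+\nR+\nG$, and the proposition follows.
\end{proof}

Lastly, we need a crude way of changing the volumes, with a constant that does not depend on the cluster or on $k$.

\begin{lemma}\label{holder}
For all $v,v'\in[0,\infty)^k$ we have $|I(v)-I(v')|\le12\sum_i|v_i-v_i'|^{2/3}$.
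\end{lemma}

\begin{proof}
It is enough to show that the volume of one cell $\Omega_i$ of a minimizer can be increased or decreased by $w>0$ at a cost of at most $12w^{2/3}$ in area. To increase it, add a distant ball.

To decrease it, where $w\le|\Omega_i|$, put $s=w^{1/3}$. By Fubini's theorem, some translate of the cubical grid of side $s$ meets $\Omega_i$ in a set of area at most $3|\Omega_i|/s$. For each cube $W$ of the grid which meets $\Omega_i$, put $m_W=|\Omega_i\cap W|$ and $b_W=\area(\Omega_i\cap\partial W)$. Then $\sum b_W\le(6/s)\sum m_W$. If the cubes are listed in increasing order of $b_W/m_W$, the same inequality holds for every initial segment of the list.

Let $G$ be the union of an initial segment and of a box cut from the next cube, chosen so that $|\Omega_i\cap G|=w$. Transfer $\Omega_i\cap G$ to $\Omega_0$. The area increases by at most $\area(\Omega_i\cap\partial G)\le6w/s+6s^2=12w^{2/3}$.
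\end{proof}

\section{Main result}

With the notation of Section \ref{prelim}, our result reads as follows.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\Sigma\subset\R^3$ be the boundary of a least area $k$-cluster with volumes $v_1,\dots,v_k>0$, and let $\varrho=\max_iv_i/\min_iv_i$. Then
$$\nR+\nF+\nE+\nV+\nG+\int_\Sigma|\sigma|^2\,dA\ \le\ C\,k\,\log\big(2\min\{k,\varrho\}\big).$$
\end{theorem}

Note that the cells are not assumed to be connected, and that no symmetry is assumed.

\begin{proof}
We first count the cells whose volume is expensive to adjust at a given length scale $r>0$. Consider all the minimizing clusters whose volumes $v'$ satisfy
\begin{equation}\label{box}
v_j/2\le v_j'\le3v_j/2,\qquad j=1,\dots,k,
\end{equation}
and denote their pressures by $p'_j$. Let $e(r)$ be the maximum, over these clusters, of the number of indices $i\geq1$ such that $v_i\geq r^3$ and $|p_i'|>1/r$. Put
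$$n(r)=e(r)+\sum_{v_i<r^3}\frac{v_i^{2/3}}{r^2},\qquad\mathcal N=k+\sum_{r\in\mathcal D}n(r),$$
where $\mathcal D=\{2^s:\ s\in\mathbb Z\}$. Clearly $n(r)\le k$. We will bound the total curvature and the number of regions by $C\mathcal N$, and estimate $\mathcal N$.

\medskip
{\it Step 1. Restoring the volumes.} We claim that, for all $r>0$ and all $w\in\R^k$ with $v+w\in[0,\infty)^k$,
\begin{equation}\label{restore}
I(v)\le I(v+w)+\frac Cr\sum_i|w_i|+Cr^2e(r)+C\sum_{v_i<r^3}\min\{|w_i|^{2/3},r^2\}.
\end{equation}

Define $w'$ by $w_i'=w_i$ if $v_i\geq r^3$ and $|w_i|\le r^3/2$, and $w_i'=0$ otherwise. If $|w_i|>r^3/2$ then $|w_i|^{2/3}\le2|w_i|/r$. So Lemma \ref{holder} gives
\begin{equation}\label{restore1}
I(v+w')\le I(v+w)+\frac Cr\sum_i|w_i|+C\sum_{v_i<r^3}\min\{|w_i|^{2/3},r^2\}.
\end{equation}

By the same lemma $I$ is continuous. Let $u$ minimize the function
$$u\longmapsto I(v+u)+\frac3r\sum_i|u_i|$$
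on the compact set where each $u_i$ lies between $0$ and $w_i'$. The vector $v+u$ satisfies (\ref{box}). Take a minimizing cluster with these volumes, and let $p'_j$ be its pressures. If $u_i\neq0$, we may move $u_i$ towards $0$, and (\ref{slope}) shows that $2|p_i'|\geq3/r$. Hence $u$ has at most $e(r)$ nonzero coordinates, each of absolute value at most $r^3$. Applying Lemma \ref{holder} once more, and then the minimality of $u$, we find
$$I(v)\le I(v+u)+12r^2e(r)\le I(v+w')+\frac3r\sum_i|w_i'|+12r^2e(r).$$
Together with (\ref{restore1}) this proves the claim.

\medskip
{\it Step 2. An area estimate.} If $G$ is a union of $J$ closed cubes of side $r$, then
\begin{equation}\label{cubes}
\area(\Sigma\cap G)\le C\big(J+n(r)\big)r^2 .
\end{equation}
Indeed, the cluster with cells $\Omega_i\setminus G$, $i\geq1$, has area at most $I(v)-\area(\Sigma\cap G)+6Jr^2$. Its volumes are $v+w$, with $\sum_i|w_i|\le Jr^3$ and $|w_i|\le v_i$. So (\ref{cubes}) follows from (\ref{restore}).

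\medskip
{\it Step 3. The total curvature.} For $a\in\R^3$ and $\rho>0$, consider the conformal map
$$\Psi_{a,\rho}:\R^3\longrightarrow\mathbb S^3\subset\R^4,\qquad\Psi_{a,\rho}(x)=\frac{\big(2\rho(x-a),\ \rho^2-|x-a|^2\big)}{\rho^2+|x-a|^2},$$
and call $\psi_{a,\rho}$ its last coordinate. The conformal factor is at most $2/\rho$. So, for any Borel set $S\subset\R^3$,
\begin{equation}\label{energy}
\int_{\Sigma\cap S}|\nabla\psi_{a,\rho}|^2dA\le\int_{\Sigma\cap S}|\nabla\Psi_{a,\rho}|^2dA=2\area\big(\Psi_{a,\rho}(\Sigma\cap S)\big)\le\frac8{\rho^2}\area(\Sigma\cap S).
\end{equation}

Fix $T>0$, and apply Lemma \ref{gny} to the measure $\mu=\min\{|\sigma|^2,T\}\,dA$ on $\Sigma$, with $J=2k+2$. Fix a smooth function $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[0,\infty)$. To each of the annuli $A_\alpha=\{r\le|x-a|<R\}$ we associate the function
$$g_\alpha=\zeta(\psi_{a,R})\,\zeta(-\psi_{a,r}),$$
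where the second factor is omitted if $r=0$. This function equals $1$ on $A_\alpha$ and is supported in $2A_\alpha$. Its gradient vanishes outside the two shells $\{R\le|x-a|<2R\}$ and $\{r/2\le|x-a|<r\}$, to which we assign the radii $R$ and $r$. By (\ref{energy}), a shell $S$ of radius $\rho$ contributes at most $C\rho^{-2}\area(\Sigma\cap S)$ to $\int_\Sigma|\nabla g_\alpha|^2dA$.

There are at most $2J$ shells, and they are pairwise disjoint. Let $J_s$ be the number of shells with radius in $[2^s,2^{s+1})$. Each of them lies in a cube of side $2^{s+3}$, so by (\ref{cubes}) they contribute together at most $C(J_s+n(2^{s+3}))$. Summing over the integers $s$ with $J_s\neq0$, we obtain a set $\mathcal D'\subset\mathcal D$ with at most $2J$ elements such that
$$\sum_{\alpha=1}^J\int_\Sigma|\nabla g_\alpha|^2\,dA\le B:=C\Big(k+\sum_{r\in\mathcal D'}n(r)\Big).$$

At least $k+1$ of the terms on the left are at most $B/(k+1)$. By Lemma \ref{disjoint}, one of the corresponding indices $\alpha$ satisfies
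$$\frac{\mu(\R^3)}{CJ}\le\mu(A_\alpha)\le\int_\Sigma|\sigma|^2g_\alpha^2\,dA\le\frac B{k+1}.$$
Thus $\mu(\R^3)\le CB$. Now $B\le C\mathcal N$, and also $B\le Ck^2$ because $n(r)\le k$. Letting $T\to\infty$, we conclude that
\begin{equation}\label{curv}
\int_\Sigma|\sigma|^2\,dA\le C\mathcal N\qquad\text{and}\qquad\int_\Sigma|\sigma|^2\,dA\le Ck^2 .
\end{equation}
The second inequality does not involve the volumes. So it holds for every minimizing $k$-cluster, and in particular for those which enter the definition of $e(r)$.

\medskip
{\it Step 4. The pressures.} We now prove that
\begin{equation}\label{N}
\mathcal N\le Ck\log\big(2\min\{k,\varrho\}\big).
\end{equation}
For each $i$, the sum of $v_i^{2/3}/r^2$ over the $r\in\mathcal D$ with $r^3>v_i$ is at most $4/3$. So we only have to estimate $\sum_{r\in\mathcal D}e(r)$. Let $\Sigma'$ be the boundary of a minimizer whose volumes satisfy (\ref{box}). Let $p'$ be the function on $\R^3$ which equals $p_j'$ on its $j$-th cell.

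Suppose $p_i'>0$. The interval $(0,p_i')$ has an open subinterval of length $p_i'/k$ which contains none of the pressures. For $t$ in this subinterval, the set $\{p'>t\}$ is bounded and contains the $i$-th cell. By the isoperimetric inequality, its boundary has area at least $v_i^{2/3}$. On this boundary $|H|\geq p_i'/k$. Since $2H^2\le|\sigma|^2$, the second inequality of (\ref{curv}) gives $(p_i'/k)^2v_i^{2/3}\le Ck^2$. The case $p_i'<0$ is symmetric, so
$$|p_i'|\le Ck^2v_i^{-1/3}.$$
An index $i$ can therefore be counted in $e(r)$ only if $v_i^{1/3}/(Ck^2)\le r\le v_i^{1/3}$. At most $C\log2k$ elements of $\mathcal D$ lie in this range. Hence $\sum_{r\in\mathcal D}e(r)\le Ck\log2k$.

For the bound in terms of $\varrho$, let $N$ be a unit normal to $\Sigma'$, and consider the matrix valued measure $M=(\mathrm{Id}-N\otimes N)\,dA$ on $\Sigma'$. By (\ref{first}), $\operatorname{div}M=2\nabla p'$ in the sense of distributions. Let $M^\varepsilon$ and $p^\varepsilon$ be mollifications of $M$ and $p'$. They have compact support, so
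$$2p^\varepsilon=\sum_{a,b=1}^3\partial_a\partial_b\Delta^{-1}M^\varepsilon_{ab}.$$
The operators $\partial_a\partial_b\Delta^{-1}$ are of weak type $(1,1)$ \cite[Chapters II and III]{stein}. Letting $\varepsilon\to0$, we get
$$\big|\{|p'|>1/r\}\big|\le Cr\area(\Sigma')\le Crk\,(\max_iv_i)^{2/3},$$
where the last inequality comes from comparison with disjoint balls. Every cell has volume at least $\frac12\min_iv_i$. So, with $r_0=\min_iv_i/(\max_iv_i)^{2/3}$, we have $e(r)\le Ck\,r/r_0$. Moreover $e(r)\le k$ for all $r$, and $e(r)=0$ if $r>(\max_iv_i)^{1/3}=\varrho r_0$. Hence $\sum_{r\in\mathcal D}e(r)\le Ck\log2\varrho$, and (\ref{N}) is proved.

\medskip
{\it Step 5. The number of regions.} Let $D\geq1$ be an integer, to be fixed below. For $r\in\mathcal D$, let $\mathcal U_r$ be the set of bounded regions $U$ which have at most $D$ faces and satisfy $r^3\le|U|<8r^3$. By the isoperimetric inequality, each $U\in\mathcal U_r$ has a face of area at least $4r^2/D$. Choose such a face, and call $U^*$ the region on its other side.

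We first check that the two cells involved are not too small. Say $U\subset\Omega_i$ and $U^*\subset\Omega_j$. If $i\neq0$, then $v_i\geq r^3$. If $j\neq0$, merging $\Omega_j$ into $\Omega_i$ removes $\Sigma_{ij}$ and changes at most two of the volumes, each by $v_j$. So Lemma \ref{holder} gives
$$4r^2/D\le\area(\Sigma_{ij})\le24\,v_j^{2/3}.$$
Thus each index $l\in\{i,j\}\setminus\{0\}$ satisfies
\begin{equation}\label{notsmall}
v_l^{2/3}\geq r^2/(6D).
\end{equation}

Join $U$ to $U^*$ whenever both belong to $\mathcal U_r$. The resulting graph has at most one cycle in each connected component, so its vertices can be properly coloured with three colours. Hence there is a subset $\mathcal U'\subset\mathcal U_r$ with $m\geq\frac13\#\mathcal U_r$ elements such that $U^*\notin\mathcal U'$ for all $U\in\mathcal U'$.

Transfer each $U\in\mathcal U'$ to the cell which contains $U^*$. No face is created, and the $m$ chosen faces disappear. The new volumes $v+w$ therefore satisfy
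$$I(v+w)\le I(v)-4mr^2/D,\qquad\sum_l|w_l|\le16mr^3 .$$
We apply (\ref{restore}) at the scale $\lambda r$, where $\lambda$ is a power of $2$. By (\ref{notsmall}), the number of indices $l$ with $w_l\neq0$ and $v_l<(\lambda r)^3$ is at most $6D\lambda^2n(\lambda r)$. After division by $r^2$ we obtain
$$\frac{4m}D\le\frac{Cm}\lambda+C\lambda^2(1+6D\lambda^2)\,n(\lambda r).$$
Choose $\lambda$, depending only on $D$, so that the first term on the right is at most $2m/D$. Then $\#\mathcal U_r\le C_D\,n(\lambda r)$, where $C_D$ depends only on $D$. Summing over $r\in\mathcal D$, we see that at most $C_D\mathcal N$ bounded regions have $D$ faces or fewer.

On the other hand, at most $2\nF/D$ regions have more than $D$ faces. By Proposition \ref{count} and (\ref{curv}),
$$\nR\le1+C_D\mathcal N+\frac{2\nF}D\le1+C_D\mathcal N+\frac CD(\nR+\mathcal N).$$
We now fix $D$ so that $C/D\le1/2$. As $\nR$ is finite, this gives $\nR\le C\mathcal N$. The theorem follows from this inequality, (\ref{curv}), Proposition \ref{count} and (\ref{N}).
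\end{proof}

\begin{remark}
The number $\nR$ includes the bounded components of $\Omega_0$. So the theorem also bounds the number of empty chambers that the bubbles might trap.
\end{remark}

We close the section with the two consequences stated in the introduction.

\begin{corollary}\label{finite}
For each $k$, the boundaries of the least area $k$-clusters in $\R^3$, for all choices of the volumes, fall into finitely many homeomorphism classes.
\end{corollary}

\begin{proof}
The space $\Sigma$ is obtained by attaching $\nF$ compact orientable surfaces to the union of $\nE$ edges and $\nV$ vertices. Each surface has genus at most $\nG$, and each edge is traversed three times in all. By Theorem \ref{main}, these data leave a finite number of possibilities, depending only on $k$.
\end{proof}

\begin{corollary}\label{average}
There is an absolute constant $C$ such that, in any least area cluster of equal volumes in $\R^3$, the number of connected components, the number of faces and the total genus of a bubble are each at most $C$ on average. In particular, for every $t>0$, all three numbers are at most $t$ for all but a proportion $3C/t$ of the bubbles.
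\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\varrho=1$, and recall that a face belongs to at most two bubbles.
\end{proof}

\section{Optimality of the estimate}\label{optimal}

The growth in Theorem \ref{main} cannot be slower than linear, whatever the volumes. Each cell contains a region, so $\nR\geq k+1$. The graph whose nodes are the regions and whose arcs are the faces is connected, so $\nF\geq k$. If $k\geq2$, the connected set $\Sigma$ is not a single face, and so every region has an edge on its boundary. An edge lies on three regions, which gives $\nE\geq(k+1)/3$.

Consequently, when $\varrho$ stays bounded, the numbers of regions, of faces and of edges of a minimizer are all comparable to $k$. For arbitrary volumes, they are determined up to a factor $C\log2k$.

The logarithm enters the proof only in Step 4, where one cell may be counted at about $\log 2k$ different scales. We do not know whether it can be removed when $\varrho$ is unbounded. We have not tried to compute the constant $C$, and the method gives no reason for $\nR$ to equal $k+1$. Heppes' conjecture therefore remains open for $k\geq5$.

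\end{document}
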